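\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.2em,itemsep=2pt}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{mukai}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
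\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Orth}{\mathrm{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mr}{mr}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\dv}{div}

\title[Cohomological dimension of automorphism groups]{Virtual cohomological dimension of automorphism groups of K3 surfaces via thin sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the virtual cohomological dimension of the automorphism group of a K3 surface for all but finitely many N\'eron--Severi lattices.
It is $\rho-2$, where $\rho$ is the Picard rank, unless the surface has neither a $(-2)$-curve nor a genus-one fibration, in which case it is $\rho-1$.
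Mukai conjectured that, for a surface with a genus-one fibration, this dimension equals the largest Mordell--Weil rank.
In Picard rank at least 6, we prove the conjecture outside a finite set of lattices, and we show by an example of rank 6 that exceptions do occur.
In each of the ranks 3, 4 and 5, the two numbers differ by the largest possible amount for infinitely many lattices.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Automorphism groups of K3 surfaces}

Let $X$ be a complex projective K3 surface with N\'eron--Severi lattice $\NS(X)$ and Picard rank $\rho(X)$.
By the Torelli theorem of Piatetski-Shapiro--Shafarevich \cite{PS71}, the group $\Aut(X)$ agrees, up to finite groups, with the quotient of $\Orth(\NS(X))$ by the subgroup generated by the reflections in vectors of square $-2$.
This quotient is hard to compute, and much of the general theory consists of finiteness theorems which say that it is rarely small.

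Nikulin and Vinberg \cite{Nik83,Nik84,Vin07} showed that, in Picard rank at least 3, only finitely many lattices give a finite group.
Brandhorst--Mezzedimi \cite{BM23} and Yu \cite{Yu25} listed the finitely many lattices for which the group is infinite and has zero entropy.
Fujiwara--Oguiso--Yu \cite{FOY26} proved that, in Picard rank at least 6, only finitely many lattices give a non-elementary hyperbolic group.

A natural measure of the size of $\Aut(X)$ is its \emph{virtual cohomological dimension} $\vcd\Aut(X)$, the cohomological dimension of a torsion-free subgroup of finite index.
Outside finite sets of lattices, the results above give $\vcd\Aut(X)\geq1$ for $\rho(X)\geq3$ and $\vcd\Aut(X)\geq2$ for $\rho(X)\geq6$.
For non-elementary groups, Takatsu \cite[Theorem~1]{Tak25} expressed $\vcd\Aut(X)$ through the covering dimension of a blown-up boundary of the ample cone.
That boundary is in general a fractal set, whose dimension still has to be found.
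Our first theorem gives the value of the invariant.

\begin{thmA}[Theorem~\ref{thm:k3-vcd}]
There is a finite set of lattices such that every K3 surface $X$ whose N\'eron--Severi lattice is not in this set satisfies
\[
 \vcd\Aut(X)=
 \begin{cases}
 \rho(X)-1 & \text{if $X$ has no $(-2)$-curve and no genus-one fibration},\\
 \rho(X)-2 & \text{otherwise}.
 \end{cases}
\]
\end{thmA}

The first case occurs only for $\rho(X)\leq4$.
When $X$ has no $(-2)$-curve, $\Aut(X)$ is arithmetic up to finite groups and the formula is classical.
The content of the theorem lies in the case where $(-2)$-curves exist.
It implies, for example, that only finitely many lattices of rank at least 4 give a virtually free automorphism group.

\subsection{Mukai's conjecture}

Suppose that $X$ admits a genus-one fibration, not necessarily with a section.
This is automatic for $\rho(X)\geq5$.
For such a fibration $\pi$, the Mordell--Weil group $\MW(\pi)$ of its Jacobian acts faithfully on $X$.
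Put
\[
 \mr(X):=\max_\pi\,\rk\MW(\pi).
\]
Then $\mr(X)\leq\vcd\Aut(X)$.
In 2018, Mukai proposed that equality holds; see \cite[Conjecture~1]{Tak25} and \cite[Remark~1.5]{FOY26}.

\begin{mukai}[Mukai]
If a K3 surface $X$ admits a genus-one fibration, then $\vcd\Aut(X)=\mr(X)$.
\end{mukai}

Takatsu \cite[Theorem~3]{Tak25} verified this when the $(-2)$-curves define a connected sphere packing and every fiber class is a point of tangency.
On the other hand, Fujiwara--Oguiso--Yu \cite[Remark~1.5]{FOY26} pointed out that the statement needs modification, because some lattices of rank 5 found by Nikulin have $\mr(X)=0$ although $\Aut(X)$ is infinite.
By Nikulin's results, this particular failure cannot happen for $\rho(X)\geq6$.
The next two theorems decide the conjecture in that range: it holds with finitely many exceptions, and the exceptions cannot be removed.

\begin{thmB}[Theorem~\ref{thm:mukai-true}]
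For all but finitely many N\'eron--Severi lattices of rank at least $6$, the K3 surface $X$ admits a genus-one fibration without reducible fibers, and
\[
 \vcd\Aut(X)=\mr(X)=\rho(X)-2.
\]
\end{thmB}

\begin{thmC}[Theorem~\ref{thm:counterexample}]
There is a K3 surface $X$ with
\[
 \rho(X)=6,\qquad \mr(X)=2,\qquad \vcd\Aut(X)=4.
\]
\end{thmC}

Fujiwara--Oguiso--Yu \cite[Theorem~1.4]{FOY26} proved that the lattices of rank at least 6 with $\mr(X)\leq1$ are finite in number.
Theorem~B replaces their bound by the optimal one, $\mr(X)\leq\rho(X)-3$.
Its proof also explains why the threshold is 6, as they ask in \cite[Question~1.9]{FOY26}; see Remark~\ref{rem:six}.
In each of the ranks $3$, $4$ and $5$, Theorem~A gives infinitely many lattices with $\mr(X)=0$ and $\vcd\Aut(X)=\rho(X)-2$ (Corollary~\ref{cor:low-rank}).

\subsection{Thin sets of hyperbolic lattices}

Theorem~A follows from a statement about lattices.
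Let $L$ be an integral lattice of signature $(1,n)$, and let $\HH$ be the associated hyperbolic $n$-space.
Each point $x\in\HH$ defines a Euclidean norm on $L\otimes\RR$.
The \emph{thin set} $\cT\subset\HH$ consists, roughly, of the points at which some nonzero sublattice of rank at most $n$ has small covolume.
The bound for the covolume grows rapidly with the rank and does not depend on $L$; see Definition~\ref{def:thin}.
The thin set contains the mirrors of all reflections in vectors of bounded square, and a horoball at every cusp.

\begin{thmD}[Theorems~\ref{thm:thin} and~\ref{thm:lattice-vcd}]
For every $N\geq1$ there is a constant $c>0$ with the following property.
Suppose that $n\geq2$ and $|\det L|\geq\exp(c(n+1)^2)$.
\begin{enumerate}
\item The connected components of $\cT$ are uniformly quasiconvex, and none of them is invariant under a subgroup of finite index in $\Orth^+(L)$.
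\item Let $G\subset\Orth^+(L)$ have finite index, and let $W\subset G$ be a normal subgroup generated by reflections in vectors $\delta\in L$ with $-N\leq\delta^2<0$.
Then $\vcd(G/W)=n$ if $W$ is trivial and $L$ is anisotropic, and $\vcd(G/W)=n-1$ otherwise.
\end{enumerate}
\end{thmD}

By (i), the mirrors fall into clusters which do not touch each other.
The boundary of a truncated Weyl chamber is therefore disconnected, and (ii) follows by duality.
The theorem also applies to birational automorphism groups of hyperk\"ahler manifolds (Corollary~\ref{cor:hk}).

The extreme case, in which no two mirrors meet even at infinity, is that of the K3 surfaces of Sierpi\'nski type studied by Kikuta \cite{Kik26}.
His examples are obtained by excluding small intersection numbers of roots through congruences, and we use this device for Theorem~C.
For Theorem~D no such restriction on the roots is available.
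We use instead the covolume inequality behind the canonical filtration of Stuhler and Grayson \cite{Stu76,Gra84}, in the manner of the non-divergence arguments of \cite{EMM98,KM98}.
The principle that the mirrors near one point of an arithmetic orbifold of large volume must form a degenerate configuration underlies the finiteness proofs for reflection groups by Nikulin \cite{Nik84} and Fisher--Hurtado \cite{FH23}.
The new step is to deduce global quasiconvexity from the local structure.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and reduces the computation of the dimension to a question of connectedness.
In Section~\ref{sec:thin} we study thin sets and prove Theorems~D and~A.
Section~\ref{sec:mukai} treats Mukai's conjecture.
It contains the proofs of Theorems~B and~C, which do not depend on Section~\ref{sec:thin}.

\section{Preliminaries}\label{sec:prelim}

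This section recalls what we need about reflection groups, cohomological dimension, K3 surfaces and quasi-geodesics.

\subsection{Hyperbolic lattices and reflection groups}\label{subsec:lattices}

A \emph{lattice} is a free abelian group $L$ of finite rank with a nondegenerate symmetric bilinear form with values in $\ZZ$.
We write $v^2:=(v,v)$, $L_\QQ:=L\otimes\QQ$ and $L_\RR:=L\otimes\RR$, and we denote the dual lattice by $L^*$.
The lattice is \emph{anisotropic} if $v^2\neq0$ for all nonzero $v\in L$.
Up to isometry, there are only finitely many lattices of given rank and determinant \cite[Chapter~9, Theorem~1.1]{Cas78}.

Let $L$ have signature $(1,n)$ with $n\geq2$.
Choose a component $\cC$ of $\{v\in L_\RR\mid v^2>0\}$, and let $\Orth^+(L)$ be its stabilizer in $\Orth(L)$.
The hyperboloid $\HH:=\{x\in\cC\mid x^2=1\}$, with $\cosh d(x,y)=(x,y)$, is a hyperbolic $n$-space.
For $x\in\HH$, the formula
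\begin{equation}\label{eq:majorant}
 |v|_x^2:=2(v,x)^2-v^2
\end{equation}
defines a Euclidean norm on $L_\RR$.
A vector $\delta$ with $\delta^2<0$ defines a \emph{mirror} $H_\delta:=\HH\cap\delta^\perp$ and the reflection $s_\delta$ in it.

\begin{definition}\label{def:datum}
Let $N\geq1$.
A \emph{reflection datum of level $N$} is a triple $(L,G,\Delta)$, where
\begin{enumerate}
\item $L$ is a lattice of signature $(1,n)$ with $n\geq2$;
\item $G$ is a subgroup of finite index in $\Orth^+(L)$;
\item $\Delta\subset L$ is a $G$-invariant set, possibly empty, such that $-N\leq\delta^2<0$ and $s_\delta\in G$ for all $\delta\in\Delta$.
\end{enumerate}
\end{definition}

Fix such a datum, and let $W\subset G$ be the normal subgroup generated by the $s_\delta$ with $\delta\in\Delta$.
By a mirror we now mean $H_\delta$ with $\delta\in\Delta$.
The mirrors form a locally finite family, since $|\delta|_x^2\leq N$ for $x\in H_\delta$.
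Let $D$ be the closure of one component of their complement, and let $\Gamma$ be its stabilizer in $G$.
We use the following standard facts \cite[Chapter~5, \S1]{VS93}.
Every $W$-orbit meets $D$ in exactly one point.
The group $W$ is generated by the reflections in the facets of $D$, and every mirror is a $W$-translate of the mirror containing some facet.
Finally,
\[
 G=W\rtimes\Gamma .
\]

Let $\cI$ be the set of primitive isotropic vectors of $L$ in the closure of $\cC$.
As in \cite[Section~2]{Tot10}, we attach to $f\in\cI$ the horoballs
\[
 B_f:=\Bigl\{x\in\HH\Bigm|(x,f)<\tfrac1{2\sqrt N}\Bigr\}
 \subset
 B'_f:=\Bigl\{x\in\HH\Bigm|(x,f)<\tfrac1{\sqrt{2N}}\Bigr\}.
\]
They form locally finite families, since $|f|_x=\sqrt2\,(x,f)$.
The Cauchy--Schwarz inequality in $x^\perp$ gives
\[
 (f,f')\leq2(x,f)(x,f')\quad(x\in\HH),
 \qquad
 |(\delta,f)|\leq\sqrt N\,(x,f)\quad(x\in H_\delta).
\]
The left-hand sides are integers, and $(f,f')>0$ for distinct $f,f'\in\cI$.
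Hence the $B'_f$ are pairwise disjoint, and
\begin{equation}\label{eq:vertical}
 H_\delta\cap B'_f\neq\varnothing\quad\Longrightarrow\quad(\delta,f)=0.
\end{equation}
By the reduction theory of arithmetic groups \cite{Bor69}, $G$ has finite covolume in $\HH$ and acts cocompactly on $\HH\setminus\bigcup_fB_f$.
In particular, every $G$-orbit accumulates at every point of the ideal boundary of $\HH$.

\subsection{Virtual cohomological dimension}\label{subsec:vcd}

The group $\Gamma\cong G/W$ is virtually torsion-free, being a subgroup of $\mathrm{GL}(L)$.
We compute its dimension from the \emph{truncated chamber} and its boundary,
\[
 D_0:=D\setminus\bigcup_{f\in\cI}B_f,
 \qquad
 \partial D_0:=D_0\cap\Bigl(\bigcup_{\delta\in\Delta}H_\delta\cup\bigcup_{f\in\cI}\overline{B_f}\Bigr).
\]
The following is an instance of the standard duality for aspherical manifolds with boundary \cite[Chapter~VIII, \S8]{Bro82}.

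\begin{proposition}\label{prop:criterion}
Every facet of $D$ meets $\partial D_0$.
Moreover, the following hold.
\begin{enumerate}
\item If $\Delta=\varnothing$ and $L$ is anisotropic, then $\vcd\Gamma=n$.
\item Otherwise $\partial D_0\neq\varnothing$ and $\vcd\Gamma\leq n-1$, with equality if and only if $\partial D_0$ is disconnected.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the upper half-space model in which $f\in\cI$ is the point at infinity.
By \eqref{eq:vertical}, all mirrors meeting $B'_f$ are vertical.
Thus $D\cap B'_f$ is either empty or the product of a convex Euclidean polyhedron of dimension $n-1$ with a vertical half-line.
It follows that $D_0$ is a topological $n$-manifold with boundary $\partial D_0$.
Moving points vertically down to the horospheres gives a deformation retraction of $D$ onto $D_0$ which maps each facet into itself.
So $D_0$ is contractible, and each facet meets $\partial D_0$.
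If $\Delta=\varnothing$, then $\partial D_0$ is the union of the horospheres.
Hence $\partial D_0$ is empty exactly in case (i).

The map $\HH\to D$ which sends a point to the representative of its $W$-orbit is continuous.
Therefore the cocompactness of $G$ on $\HH\setminus\bigcup_fB_f$ implies that of $\Gamma$ on $D_0$.
If $\Gamma'\subset\Gamma$ is torsion-free of finite index, then $D_0/\Gamma'$ is a compact aspherical manifold.
The cohomological dimension of $\Gamma'$ is then the largest $k$ for which
\[
 H^k(\Gamma';\ZZ\Gamma')\cong H^k_c(D_0;\ZZ)\cong H_{n-k}(D_0,\partial D_0;\ZZ)
\]
is nonzero \cite[Chapter~VIII, \S\S6--8]{Bro82}.
For $k=n$, this group is nonzero if and only if $\partial D_0$ is empty.
For $k=n-1$, it is nonzero if and only if $\partial D_0$ has at least two components.
\end{proof}

\subsection{K3 surfaces}\label{subsec:k3}

All K3 surfaces are complex and projective.
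For the facts in this subsection, see \cite[Chapters~8, 11, 14 and~15]{Huy16}.
The lattice $\NS(X)$ is even of signature $(1,\rho(X)-1)$, and $\rho(X)\leq20$.
Conversely, every even lattice of signature $(1,\rho-1)$ with $\rho\leq10$ is the N\'eron--Severi lattice of a K3 surface \cite[Corollary~2.9]{Mor84}.

A \emph{root} is a vector of square $-2$.
The set $\Delta_X$ of roots of $\NS(X)$ is nonempty if and only if $X$ contains a $(-2)$-curve.
For $\rho(X)\geq3$, the triple $(\NS(X),\Orth^+(\NS(X)),\Delta_X)$ is a reflection datum of level $2$, and we take for $D$ the intersection of $\HH$ with the nef cone.

\begin{theorem}[Piatetski-Shapiro--Shafarevich \cite{PS71}]\label{thm:torelli}
The natural homomorphism $\Aut(X)\to\Gamma$ has finite kernel, and its image has finite index.
\end{theorem}

The group $\Aut(X)$ acts faithfully on $H^2(X,\ZZ)$, so it is virtually torsion-free.
Hence $\vcd\Aut(X)=\vcd\Gamma$.

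For a primitive isotropic vector $f$ in an even lattice $L$ of signature $(1,\rho-1)$, put
\[
 M_f:=(L\cap f^\perp)/\ZZ f.
\]
This is an even negative definite lattice of rank $\rho-2$.
Let $\dv(f)$ be the positive generator of $(f,L)\subset\ZZ$.
Computing in a basis of $L$ adapted to $\ZZ f\subset L\cap f^\perp\subset L$, one finds
\begin{equation}\label{eq:det-frame}
 |\det L|=\dv(f)^2\,|\det M_f|.
\end{equation}
If $L=\NS(X)$, then, up to sign and the action of $W$, the primitive isotropic vectors are exactly the fiber classes of the genus-one fibrations $\pi:X\to\PP^1$.
The fibration with fiber class $f$ has no reducible fiber if and only if $M_f$ has no root.
The Shioda--Tate formula reads
\begin{equation}\label{eq:shioda-tate}
 \rk\MW(\pi)=\rho(X)-2-\rk(M_f)_{\mathrm{rt}},
\end{equation}
where $(M_f)_{\mathrm{rt}}$ is the sublattice generated by the roots.

\subsection{Quasi-geodesics}\label{subsec:quasi}

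We need the stability of local quasi-geodesics in the following form.
The constants do not depend on $n$, because the hyperbolicity constant of $\HH$ does not.

\begin{theorem}[{See \cite[Chapitre~3, \S1]{CDP90}}]\label{thm:local-global}
There are absolute constants $\ell,C\geq1$ with the following property.
Let $\gamma$ be a rectifiable path in $\HH$ from $a$ to $b$.
Suppose that, for every subpath of length $s\leq\ell$, the distance between its endpoints is at least $s-6$.
Then the geodesic segment $[a,b]$ lies in the closed $C$-neighbourhood of $\gamma$.
\end{theorem}

We fix $\ell$ and $C$ for the rest of the paper.
A subset $Y\subset\HH$ is \emph{$C$-quasiconvex} if every geodesic segment with endpoints in $Y$ lies in the closed $C$-neighbourhood of $Y$.

\section{Thin sets of hyperbolic lattices}\label{sec:thin}

Throughout this section, $L$ is a lattice of signature $(1,n)$ with $n\geq2$, and $N\geq1$ is fixed.

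\subsection{Definition and fundamental properties}

For a subspace $V\subset L_\QQ$ and $x\in\HH$, let $h_V(x)$ be the covolume of $L\cap V$ in $V_\RR$ with respect to the norm \eqref{eq:majorant}.
Thus $h_0=1$ and $h_{L_\QQ}=|\det L|^{1/2}$.

We describe how the norm varies along a geodesic.
Let $x\in\HH$ and $u\in x^\perp$ with $u^2=-1$, and put $\gamma_u(t):=x\cosh t+u\sinh t$.
Consider the linear forms
\[
 \lambda_\pm(v):=\tfrac1{\sqrt2}(v,x\pm u),\qquad
 \lambda_i(v):=(v,u_i)\quad(2\leq i\leq n),
\]
where the $u_i$ form an orthogonal basis of $\{x,u\}^\perp$ with $u_i^2=-1$.
Then
\begin{align}
 (v,w)&=\lambda_+(v)\lambda_-(w)+\lambda_-(v)\lambda_+(w)-\sum_i\lambda_i(v)\lambda_i(w),\label{eq:form}\\
 |v|^2_{\gamma_u(t)}&=e^{2t}\lambda_+(v)^2+e^{-2t}\lambda_-(v)^2+\sum_i\lambda_i(v)^2.\label{eq:norm-t}
\end{align}
In particular, these forms are orthonormal coordinates for $|\cdot|_x$.

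\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}
\item For $x\in\HH$ and $s>0$, only finitely many $V$ satisfy $h_V(x)\leq s$.
\item $h_{V+V'}\,h_{V\cap V'}\leq h_V\,h_{V'}$ for all $V,V'$.
\item The function $h_V^2$ is convex along geodesics, and $\log h_V$ is $1$-Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\dim V=k$, then $h_V(x)$ is the norm of a generator of $\bigwedge^k(L\cap V)\subset\bigwedge^kL$, and this generator determines $V$.
This gives (i).
Assertion (ii) is the standard inequality for covolumes of primitive sublattices of a Euclidean lattice; see \cite{Stu76,Gra84} or \cite[Lemma~5.6]{EMM98}.
By \eqref{eq:norm-t} and the Cauchy--Binet formula, $h_V(\gamma_u(t))^2$ is a linear combination of $e^{2t}$, $1$ and $e^{-2t}$ with nonnegative coefficients.
This gives (iii).
\end{proof}

The next two lemmas show that the covolumes of nested subspaces can be decreased together and increased together.

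\begin{lemma}\label{lem:nested}
Let $0\neq V\subset V'\subset L_\QQ$ and $s,s'>0$.
If the sets $\{h_V\leq s\}$ and $\{h_{V'}\leq s'\}$ are both nonempty, then they intersect.
\end{lemma}

\begin{proof}
Suppose that $x,y\in\HH$ satisfy
\begin{equation}\label{eq:compare}
 |(v,y)|\leq|(v,x)|\qquad\text{for all }v\in V'_\RR.
\end{equation}
Then $|\cdot|_y\leq|\cdot|_x$ on $V'_\RR$, so $h_V(y)\leq h_V(x)$ and $h_{V'}(y)\leq h_{V'}(x)$.
It is therefore enough to find, for each $x$, a point $y$ which satisfies \eqref{eq:compare} and $h_{V'}(y)\leq s'$.

Suppose first that $V'$ is nondegenerate.
If it is negative definite, take any $y\in\HH$ orthogonal to $V'$.
Otherwise, its orthogonal complement is negative definite.
The orthogonal projection $x'$ of $x$ to $V'_\RR$ then lies in $\cC$ and satisfies $x'^2\geq1$, and we take $y:=x'/\sqrt{x'^2}$.
In both cases \eqref{eq:compare} holds, and $h_{V'}(y)=|\det(L\cap V')|^{1/2}$.
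Since $x$ was arbitrary, this value is the minimum of $h_{V'}$, so it is at most $s'$.

Suppose next that $V'$ is degenerate.
Choose $f\in\cI\cap V'$ orthogonal to $V'$, and put
\[
 y_t:=e^{-t}x+\frac{\sinh t}{(x,f)}\,f\in\HH\qquad(t\geq0).
\]
Then $(v,y_t)=e^{-t}(v,x)$ for $v\in V'_\RR$, so \eqref{eq:compare} holds.
As $t\to\infty$, the form $|v|_{y_t}^2$ on $V'_\RR$ converges to the degenerate form $-v^2$.
Hence $h_{V'}(y_t)\to0$, and we take $y=y_t$ for large $t$.
\end{proof}

\begin{lemma}\label{lem:expand}
Let $x\in\HH$, and let $v,w\in L_\RR$ be nonzero.
Then there is $y\in\HH$ with $d(x,y)=4$ such that
\[
 \log h_V(y)\geq\log h_V(x)+1
\]
for every $V\subset L_\QQ$ with $v\in V_\RR\subset w^\perp$.
\end{lemma}

\begin{proof}
We may assume that $|v|_x=|w|_x=1$.
Let $u$ be as above, and let $v\in V_\RR\subset w^\perp$.
With respect to $|\cdot|_x$, let $p_\pm\in[0,1]$ be the squared norms of the restrictions of $\lambda_\pm$ to $V_\RR$, and let $p_0$ be their inner product.
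By \eqref{eq:norm-t}, the form $|\cdot|^2_{\gamma_u(t)}$ is a perturbation of $|\cdot|_x^2$ of rank at most two.
Taking determinants on $V_\RR$, we obtain for $t\geq0$
\begin{align*}
 \frac{h_V(\gamma_u(t))^2}{h_V(x)^2}
 &=\bigl(1+(e^{2t}-1)p_+\bigr)\bigl(1-(1-e^{-2t})p_-\bigr)+(e^{2t}-1)(1-e^{-2t})p_0^2\\
 &\geq e^{2t}p_+(1-p_-).
\end{align*}
Since $v\in V_\RR$, we have $p_+\geq\lambda_+(v)^2$.
By \eqref{eq:form}, the linear form $\mu:=(\,\cdot\,,w)$ has norm one, and its inner product with $\lambda_-$ is $\lambda_+(w)$.
On $V_\RR$, the form $\lambda_-$ agrees with $\lambda_--\lambda_+(w)\mu$, so $p_-\leq1-\lambda_+(w)^2$.
Therefore
\begin{equation}\label{eq:growth}
 h_V(\gamma_u(t))\geq e^t\,|\lambda_+(v)\lambda_+(w)|\,h_V(x).
\end{equation}

It remains to choose $u$.
Since $n\geq2$, there is a plane in $x^\perp$ containing the projections of $v$ and $w$.
Let $u=u(\theta)$ run through its unit circle.
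Then $\sqrt2\,\lambda_+(v)=\alpha+\beta\cos(\theta-\theta_0)$ with $\alpha^2+\beta^2=1$.
The geometric mean of the absolute value of this function is the Mahler measure of the polynomial $\frac\beta2z^2+\alpha z+\frac\beta2$.
By Jensen's formula, it is at least $\frac12\max\{|\alpha|,|\beta|\}\geq\frac1{2\sqrt2}$.
So $|\lambda_+(v)|$ has geometric mean at least $1/4$, and the same holds for $|\lambda_+(w)|$.
Geometric means are multiplicative, so $|\lambda_+(v)\lambda_+(w)|\geq1/16$ for some $u$, which does not depend on $V$.
Since $e^4/16>e$, the point $y:=\gamma_u(4)$ has the required property by \eqref{eq:growth}.
\end{proof}

Let $\cV$ be the set of subspaces $V\subset L_\QQ$ other than $0$ and $L_\QQ$.
With $\ell$ and $C$ as in Theorem~\ref{thm:local-global}, we set
\begin{equation}\label{eq:R}
 R:=\max\{C+7,\ 2\ell+1,\ \log N\}.
\end{equation}

\begin{definition}\label{def:thin}
For a subspace $V\subset L_\QQ$, put
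\[
 \varphi_V:=\log h_V-R\,(\dim V)^2,
 \qquad
 A_V:=\{x\in\HH\mid\varphi_V(x)\leq0\}.
\]
Let $A_V^+$ be the closed $1$-neighbourhood of $A_V$.
The \emph{thin set} of $L$ is
\[
 \cT:=\bigcup_{V\in\cV}A_V^+.
\]
\end{definition}

By Lemma~\ref{lem:basic}, the sets $A_V$ and $A_V^+$ are closed and convex, and they form locally finite families.
The set $\cT$ is invariant under $\Orth^+(L)$.
For a reflection datum of level $N$, we have $h_{\QQ\delta}\leq\sqrt N\leq e^R$ on $H_\delta$, and $h_{\QQ f}\leq1$ on $\overline{B_f}$.
Hence
\begin{equation}\label{eq:boundary-thin}
 \partial D_0\subset\cT.
\end{equation}

We call $V$ and $V'$ \emph{nested} if one of them contains the other.
The quadratic term in $\varphi_V$ is chosen for the sake of the following inequality.

\begin{lemma}\label{lem:gain}
If $V$ and $V'$ are not nested, then
\[
 \varphi_{V+V'}+\varphi_{V\cap V'}\leq\varphi_V+\varphi_{V'}-2R.
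\]
\end{lemma}

\begin{proof}
Let $k,k',j$ be the dimensions of $V,V',V\cap V'$.
Then
\[
 (k+k'-j)^2+j^2-k^2-k'^2=2(k-j)(k'-j)\geq2,
\]
and we apply Lemma~\ref{lem:basic}~(ii).
\end{proof}

\subsection{Quasiconvexity}

In this subsection, we assume that the determinant is large:
\begin{equation}\label{eq:large}
 \varphi_{L_\QQ}=\tfrac12\log|\det L|-R(n+1)^2\geq C+1.
\end{equation}
This holds if $|\det L|\geq\exp(c(n+1)^2)$ with $c:=4R$, a constant which depends only on $N$.

We first show that nearby points of $\cT$ can be joined efficiently inside $\cT$.

\begin{proposition}\label{prop:short-path}
Any two points $a,b\in\cT$ with $d(a,b)\leq\ell$ are joined by a path in $\cT$ of length at most $d(a,b)+6$.
\end{proposition}

\begin{proof}
Choose $V,V'\in\cV$ with $a\in A_V^+$ and $b\in A_{V'}^+$.

Suppose first that $V$ and $V'$ are not nested.
By the Lipschitz property, $\varphi_V(a)\leq1$ and $\varphi_{V'}(a)\leq\ell+1$.
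Lemma~\ref{lem:gain} and \eqref{eq:R} give
\[
 \varphi_{V+V'}(a)+\varphi_{V\cap V'}(a)\leq\ell+2-2R\leq-2\ell.
\]
Thus $\varphi_Z(a)\leq-\ell$ for $Z=V+V'$ or for $Z=V\cap V'$.
Since $\varphi_0=0$ and $\varphi_{L_\QQ}>0$, we have $Z\in\cV$.
The closed ball of radius $\ell$ about $a$ lies in $A_Z$.
Hence the segment $[a,b]$ lies in $\cT$.

Suppose next that $V$ and $V'$ are nested.
By Lemma~\ref{lem:nested}, there is a point $p\in A_V\cap A_{V'}$.
Choose $a'\in A_V$ and $b'\in A_{V'}$ with $d(a,a')\leq1$ and $d(b,b')\leq1$.
Let $a''\in[p,a']$ and $b''\in[p,b']$ be the points at which the incircle of the triangle $pa'b'$ touches these sides.
For a degenerate triangle, both are the middle vertex.
By convexity, $a''\in A_V$ and $b''\in A_{V'}$.
Moreover,
\[
 d(a',a'')+d(b'',b')=d(a',b'),\qquad d(a'',b'')\leq\log3<2,
\]
since the inradius of a hyperbolic triangle is at most $\frac12\log3$.
In particular, $[a'',b'']\subset A_V^+\cup A_{V'}^+$.
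The broken geodesic through $a,a',a'',b'',b',b$ therefore lies in $\cT$.
Its length is at most $d(a',b')+4\leq d(a,b)+6$.
\end{proof}

We next find a point far from $\cT$.

\begin{proposition}\label{prop:hole}
There is a point $x_0\in\HH$ with $d(x_0,\cT)>C$.
\end{proposition}

\begin{proof}
Put $\Phi(x):=\min_{V\in\cV}\varphi_V(x)$.
The minimum exists by Lemma~\ref{lem:basic}~(i).
Each $\varphi_V$ is $1$-Lipschitz, so $d(x,\cT)\geq\Phi(x)-1$.
It suffices to show that $m:=\sup\Phi$ is larger than $C+1$.

Suppose that $m\leq C+1$.
Choose $x$ with $\Phi(x)>m-\frac12$, and consider the nonempty set
\[
 \cF:=\{V\in\cV\mid\varphi_V(x)\leq m+5\}.
\]
We claim that any $V,V'\in\cF$ are nested.
The subspace $V+V'$ either belongs to $\cV$ or equals $L_\QQ$.
In both cases $\varphi_{V+V'}(x)\geq m-\frac12$, in the second case by \eqref{eq:large}.
The subspace $V\cap V'$ either belongs to $\cV$ or is zero.
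In both cases $\varphi_{V\cap V'}(x)\geq m-C-1$.
If $V$ and $V'$ were not nested, Lemma~\ref{lem:gain} would give
\[
 2m-C-\tfrac32\leq2m+10-2R,
\]
contrary to $R\geq C+7$.
This proves the claim.

Thus $\cF$ is a chain.
Choose a nonzero vector $v$ in its smallest member and a nonzero vector $w$ orthogonal to its largest member.
Let $y$ be the point given by Lemma~\ref{lem:expand}.
For $V\in\cF$, we have $\varphi_V(y)\geq\varphi_V(x)+1>m+\frac12$.
For $V\in\cV\setminus\cF$, we have $\varphi_V(y)\geq\varphi_V(x)-4>m+1$.
Hence $\Phi(y)>m$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:thin}
Assume \eqref{eq:large}.
Then every connected component $Y$ of $\cT$ is $C$-quasiconvex, and no subgroup of finite index in $\Orth^+(L)$ preserves $Y$.
\end{theorem}

\begin{proof}
The set $Y$ is a connected, locally finite union of closed convex sets.
So it is closed, and any $a,b\in Y$ are joined by a broken geodesic in $Y$.
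By the Arzel\`a--Ascoli theorem, there is a shortest path $\gamma$ in $Y$ from $a$ to $b$.
A subpath of $\gamma$ of length $s\leq\ell$ is again a shortest path, and its endpoints $a_1,b_1$ are at distance at most $\ell$.
Proposition~\ref{prop:short-path} gives $s\leq d(a_1,b_1)+6$.
By Theorem~\ref{thm:local-global}, $[a,b]$ lies in the $C$-neighbourhood of $\gamma\subset Y$.
Thus $Y$ is $C$-quasiconvex.

Suppose that a subgroup of finite index preserves $Y$.
Then $Y$ contains an orbit of this subgroup, so it accumulates at every ideal point.
Let $x_0$ be as in Proposition~\ref{prop:hole}.
Choose sequences $a_i,b_i\in Y$ converging to the two ends of a geodesic line through $x_0$.
Then $d(x_0,[a_i,b_i])\to0$, and quasiconvexity gives $d(x_0,Y)\leq C$.
This contradicts the choice of $x_0$.
\end{proof}

\subsection{The dimension formula}

We now return to reflection data and complete the proof of Theorem~D.

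\begin{theorem}\label{thm:lattice-vcd}
Let $(L,G,\Delta)$ be a reflection datum of level $N$ satisfying \eqref{eq:large}.
Then
\[
 \vcd(G/W)=
 \begin{cases}
 n & \text{if $\Delta=\varnothing$ and $L$ is anisotropic},\\
 n-1 & \text{otherwise}.
 \end{cases}
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:criterion}, we only have to exclude the case in which $\partial D_0$ is nonempty and connected.
In that case, by \eqref{eq:boundary-thin}, it lies in a single component $Y$ of $\cT$.
The group $G$ permutes the components of $\cT$.
Since $\Gamma$ preserves $\partial D_0$, it preserves $Y$.
The reflection in a facet of $D$ fixes a point of $\partial D_0$ by Proposition~\ref{prop:criterion}, so it also preserves $Y$.
These reflections generate $W$.
Hence $G=W\rtimes\Gamma$ preserves $Y$, which contradicts Theorem~\ref{thm:thin}.
\end{proof}

\begin{theorem}\label{thm:k3-vcd}
There is an absolute constant $c$ with the following property.
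Let $X$ be a K3 surface with $|\det\NS(X)|\geq\exp(c\,\rho(X)^2)$.
Then $\vcd\Aut(X)=\rho(X)-1$ if $X$ has no $(-2)$-curve and no genus-one fibration, and $\vcd\Aut(X)=\rho(X)-2$ otherwise.
In particular, this formula holds for all but finitely many N\'eron--Severi lattices.
\end{theorem}

\begin{proof}
For $\rho(X)\geq3$, apply Theorem~\ref{thm:lattice-vcd} with $N=2$, together with Theorem~\ref{thm:torelli}.
For $\rho(X)\leq2$, the formula is classical and has no exceptions.
Indeed, $\Aut(X)$ is virtually infinite cyclic if $\rho(X)=2$ and $\NS(X)$ has no roots and no nonzero isotropic vectors, and it is finite in all other cases \cite[\S7]{PS71}.
The last assertion holds because $\rho(X)\leq20$, and there are only finitely many lattices of bounded rank and determinant.
\end{proof}

Since a virtually free group has virtual cohomological dimension at most one, we obtain the following.

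\begin{corollary}
Only finitely many lattices of rank at least $4$ occur as N\'eron--Severi lattices of K3 surfaces with virtually free automorphism group.
\end{corollary}

Theorem~\ref{thm:lattice-vcd} also applies to a projective irreducible holomorphic symplectic manifold $X$, with the Beauville--Bogomolov--Fujiki form on $\NS(X)$.
Let $\Bir^*(X)$ be the image of its birational automorphism group in $\Orth(\NS(X))$.

\begin{corollary}\label{cor:hk}
Fix a deformation type of irreducible holomorphic symplectic manifolds, and let $X$ be a projective manifold of this type with $\rho(X)\geq3$.
Outside a finite set of N\'eron--Severi lattices, $\vcd\Bir^*(X)$ equals $\rho(X)-1$ if $\NS(X)$ is anisotropic and $X$ has no prime exceptional divisor, and it equals $\rho(X)-2$ otherwise.
\end{corollary}

\begin{proof}
We use Markman's results \cite[Proposition~6.2, Theorem~6.18 and Lemma~6.23]{Mar11}.
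The monodromy operators which preserve the Hodge structure restrict to a subgroup $G$ of finite index in $\Orth^+(\NS(X))$.
The reflections in prime exceptional divisors are such operators.
They generate a normal subgroup $W\subset G$, and $G=W\rtimes\Bir^*(X)$.

Let $\Delta$ be the union of the $G$-orbits of the primitive classes proportional to prime exceptional divisors.
For such a class $\delta$, the reflection $s_\delta$ preserves $H^2(X,\ZZ)$.
Hence $\delta^2$ divides $N:=2\,|\det H^2(X,\ZZ)|$, and $(\NS(X),G,\Delta)$ is a reflection datum of level $N$.
Both $N$ and the bound $\rho(X)\leq b_2(X)-2$ depend only on the deformation type, so Theorem~\ref{thm:lattice-vcd} applies to all but finitely many lattices.
\end{proof}

\section{Mukai's conjecture}\label{sec:mukai}

If a K3 surface $X$ with $\rho(X)\geq3$ admits a genus-one fibration, then Proposition~\ref{prop:criterion} gives
\begin{equation}\label{eq:sandwich}
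 0\leq\mr(X)\leq\vcd\Aut(X)\leq\rho(X)-2.
\end{equation}
Outside a finite set of lattices, the last inequality is an equality by Theorem~\ref{thm:k3-vcd}.
Mukai's conjecture then amounts to the existence of a genus-one fibration without reducible fibers.

\subsection{Case of Picard rank at least 6}

\begin{theorem}\label{thm:mukai-true}
For every $\rho\geq6$, all but finitely many even lattices $L$ of signature $(1,\rho-1)$ contain a primitive isotropic vector $f$ such that $M_f$ has no root.
Consequently, outside a finite set of N\'eron--Severi lattices, a K3 surface $X$ with $\rho(X)\geq6$ admits a genus-one fibration without reducible fibers and satisfies
\[
 \vcd\Aut(X)=\mr(X)=\rho(X)-2.
\]
\end{theorem}

We first find an isotropic vector $f$ for which $M_f$ has large determinant, and then vary $M_f$ in its genus.

\begin{lemma}\label{lem:large-frame}
Let $L$ be an even lattice of signature $(1,\rho-1)$ with $\rho\geq6$.
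Then there is a primitive isotropic vector $f\in L$ with
\[
 |\det M_f|\geq\tfrac12\,|\det L|^{1/\rho}.
\]
\end{lemma}

\begin{proof}
Let $E$ be the exponent of $A:=L^*/L$.
Since $A$ is generated by $\rho$ elements, $E\geq|\det L|^{1/\rho}$.
The induced form $b:A\times A\to\QQ/\ZZ$ is nondegenerate, so its values generate the cyclic group of order $E$.
The subgroup generated by the values $b(y,y)$ contains all $2b(y,y')$, so its order $E'$ is at least $E/2$.
For each prime $p$, the $p$-part of this cyclic subgroup is generated by a single value $b(y_p,y_p)$, with $y_p$ in the $p$-part of $A$.
Lifting $\sum_py_p$, we obtain $y\in L^*$ such that the rational number $y^2$ has denominator $E'$.

After adding to $y$ a large multiple of a negative vector of $L$, we may assume that $y^2<0$.
Then $y^\perp\subset L_\QQ$ is indefinite of dimension $\rho-1\geq5$.
By Meyer's theorem \cite[Chapter~6, \S1]{Cas78}, it contains a primitive isotropic vector $f\in L$.
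The image of $y$ in $f^\perp/\QQ f$ lies in $M_f^*$ and has square $y^2$.
Hence $(\det M_f)\,y^2\in\ZZ$, so $E'$ divides $\det M_f$.
\end{proof}

The next lemma is well known when $\dv(f)=1$.
We prove it for arbitrary $f$.

\begin{lemma}\label{lem:genus}
Let $L$ be an even lattice of signature $(1,\rho-1)$ with $\rho\geq3$, and let $f\in L$ be primitive isotropic.
Then every lattice $M'$ in the genus of $M_f$ is isometric to $M_{f'}$ for some primitive isotropic $f'\in L$.
\end{lemma}

\begin{proof}
Choose an isotropic vector $g\in L_\QQ$ with $(f,g)=1$.
Let $P$ be the span of $f$ and $g$, and identify $P^\perp$ with $f^\perp/\QQ f=(M_f)_\QQ$.
By the Hasse--Minkowski theorem, we may regard $M'$ as a lattice in $P^\perp$.
For each prime $p$, there is an isometry $\sigma_p$ of $P^\perp\otimes\QQ_p$ which maps $M_f\otimes\ZZ_p$ onto $M'\otimes\ZZ_p$.
We take $\sigma_p=1$ for almost all $p$.
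Every $\ZZ_p$-lattice is preserved by some reflection, so we may assume that $\det\sigma_p=1$.

Let $t_p\in\QQ_p^\times$ represent the spinor norm of $\sigma_p$, with $t_p=1$ if $\sigma_p=1$.
Extend $\sigma_p$ to $L\otimes\QQ_p$ by $f\mapsto t_pf$ and $g\mapsto t_p^{-1}g$.
This map of $P\otimes\QQ_p$ has spinor norm $t_p$, so the extension $\widetilde\sigma_p$ has determinant one and trivial spinor norm.
Hence the lattice $L'\subset L_\QQ$ with completions $\widetilde\sigma_p(L\otimes\ZZ_p)$ lies in the spinor genus of $L$.
By Eichler's theorem, an indefinite spinor genus of rank at least three consists of one class \cite[104:5]{OM63}.
Thus $L'\cong L$.

Each $\widetilde\sigma_p$ preserves the line spanned by $f$ and induces $\sigma_p$ on the quotient of $f^\perp$ by this line.
Therefore the image of $L'\cap f^\perp$ in $f^\perp/\QQ f$ is $M'$.
We take for $f'$ the image of a generator of $L'\cap\QQ f$ under an isometry $L'\to L$.
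\end{proof}

The last ingredient is an averaging argument, of the kind used by Conway--Thompson for unimodular lattices \cite[Chapter~II, \S9]{MH73}.

\begin{lemma}\label{lem:rootless}
For each $m\geq4$ there is $d_m$ such that every genus of even negative definite lattices of rank $m$ with $|\det|\geq d_m$ contains a lattice without roots.
\end{lemma}

\begin{proof}
Let $M$ belong to such a genus, and put $d:=|\det M|$ and $q(v):=-v^2/2$.
By Siegel's theorem \cite{Sie35}, the average number of roots of the lattices in the genus, weighted by the inverse orders of their isometry groups, is
\[
 c_m\,d^{-1/2}\prod_p\alpha_p,
 \qquad
 \alpha_p:=\lim_{k\to\infty}\frac{\#\{v\in M/p^kM\mid q(v)\equiv1\bmod p^k\}}{p^{k(m-1)}}.
\]
Here $c_m$ depends only on $m$.
For $p\nmid2d$, counting the points of a smooth quadric over $\FF_p$ gives $\alpha_p=1\pm p^{-\lfloor m/2\rfloor}\leq1+p^{-2}$.

For arbitrary $p$, multiplication by $u\in(\ZZ/p^k\ZZ)^\times$ maps the solutions of $q\equiv1$ bijectively onto those of $q\equiv u^2$.
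The group $(\ZZ/p^k\ZZ)^\times$ contains at least $p^k/8$ squares.
Since $M/p^kM$ has $p^{km}$ elements, it follows that $\alpha_p\leq8$.

Let $\omega(2d)$ be the number of prime divisors of $2d$.
Then the average is at most $c_m\,\zeta(2)\,8^{\omega(2d)}d^{-1/2}$.
Since $8^{\omega(2d)}=O(d^{1/4})$, this is less than one for large $d$, and then some lattice in the genus has no root.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mukai-true}]
All but finitely many lattices $L$ of rank $\rho$ satisfy $|\det L|\geq(2d_{\rho-2})^\rho$.
For such $L$, Lemma~\ref{lem:large-frame} gives $f$ with $|\det M_f|\geq d_{\rho-2}$.
By Lemmas~\ref{lem:rootless} and~\ref{lem:genus}, there is $f'$ such that $M_{f'}$ has no root.
If $L=\NS(X)$, we may assume that $f'$ is the fiber class of a genus-one fibration.
This fibration has no reducible fiber, so $\mr(X)=\rho(X)-2$ by \eqref{eq:shioda-tate}.
We conclude by \eqref{eq:sandwich} and the bound $\rho(X)\leq20$.
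\end{proof}

\begin{remark}\label{rem:six}
The threshold $6$ comes from Lemma~\ref{lem:large-frame}.
It is the least rank in which Meyer's theorem applies to the orthogonal complement of a vector, so that any prescribed class of $L^*/L$ survives in some $M_f^*$.
In lower rank, the lattices $M_f$ can all be isometric to one fixed lattice while $|\det L|$ tends to infinity, as in the next subsection.
\end{remark}

\subsection{Case of Picard ranks 3, 4 and 5}

Let $U(k)$ be the lattice with Gram matrix $\left(\begin{smallmatrix}0&k\\k&0\end{smallmatrix}\right)$, and let $D_4$ be negative definite.
The third family in the following proof is due to Nikulin \cite[Theorem~0.2.6]{Nik83}.

\begin{corollary}\label{cor:low-rank}
For each $\rho\in\{3,4,5\}$, there are infinitely many N\'eron--Severi lattices of rank $\rho$ for which $X$ admits a genus-one fibration and
\[
 \mr(X)=0,\qquad\vcd\Aut(X)=\rho-2.
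\]
\end{corollary}

\begin{proof}
Consider the lattices
\[
 U(p)\oplus\langle-2\rangle,\qquad
 U(p)\oplus\langle-2\rangle^{\oplus2},\qquad
 \langle2\cdot4^k\rangle\oplus D_4,
\]
where $p\equiv3\pmod4$ is prime and $k\geq1$.
They are isotropic and occur as N\'eron--Severi lattices.
By Theorem~\ref{thm:k3-vcd} and \eqref{eq:shioda-tate}, it is enough to show that $M_f\cong\langle-2\rangle^{\oplus(\rho-2)}$ for every primitive isotropic $f$.

In the first two families, write $f=(a,b,v)$ with $v\in\ZZ^{\rho-2}$.
The sum of the squares of the coordinates of $v$ equals $pab$.
Since $-1$ is not a square modulo $p$, this forces $v\equiv0\pmod p$, so $p$ divides $\dv(f)$.
In the third family, identify $D_4$ with the Hurwitz quaternions, the square of a vector being $-2$ times its reduced norm.
If $f=(a,v)$, then $v$ has norm $4^ka^2$.
A Hurwitz quaternion with norm divisible by $4$ is divisible by $2$, so $2^k$ divides $v$ and hence $\dv(f)$.

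In all cases, \eqref{eq:det-frame} shows that $2^{\rho-2}/|\det M_f|$ is the square of an integer.
By reduction theory, the only even negative definite lattice of rank $\rho-2\leq3$ with this property is $\langle-2\rangle^{\oplus(\rho-2)}$.
\end{proof}

\subsection{A counterexample in Picard rank 6}

\begin{theorem}\label{thm:counterexample}
Let $X$ be a K3 surface with N\'eron--Severi lattice
\[
 L:=U(7)\oplus\begin{pmatrix}-2&-1\\-1&-4\end{pmatrix}^{\oplus2}.
\]
Then $\mr(X)=2$ and $\vcd\Aut(X)=4$.
\end{theorem}

Such a surface exists, since $L$ is even of signature $(1,5)$.
Put $\cO:=\ZZ\bigl[\tfrac{1+\sqrt{-7}}2\bigr]$.
We identify $L$ with $\ZZ^2\oplus\cO^2$, where
\[
 (a,b,z,w)^2=14ab-2|z|^2-2|w|^2.
\]
Let $\varepsilon:L\to\FF_7^2$ send $(a,b,z,w)$ to the reduction of $(z,w)$ modulo $\sqrt{-7}$.
Complex conjugation acts trivially on $\cO/\sqrt{-7}\,\cO=\FF_7$.
Therefore
\begin{equation}\label{eq:mod-seven}
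 (v,v')\equiv-2\,\varepsilon(v)\cdot\varepsilon(v')\pmod7,
\end{equation}
where the dot is the standard inner product on $\FF_7^2$.
Since $-1$ is not a square modulo $7$, it follows that
\begin{equation}\label{eq:seven-divides}
 v^2\in7\ZZ\quad\Longrightarrow\quad\varepsilon(v)=0\quad\Longrightarrow\quad(v,L)\subset7\ZZ.
\end{equation}

\begin{lemma}\label{lem:two-roots}
For every primitive isotropic $f\in L$, the lattice $M_f$ contains two linearly independent roots.
\end{lemma}

\begin{proof}
Since $7L^*\subset L$, the number $\dv(f)$ divides $7$, and it equals $7$ by \eqref{eq:seven-divides}.
As $|\det L|=7^4$, we have $|\det M_f|=49$ by \eqref{eq:det-frame}.
Let $M$ be $M_f$ with the sign of the form reversed.
We look for two independent vectors of square $2$ in $M$.
Recall that a Euclidean lattice of rank $m$ and determinant $d$ has a nonzero vector of square at most $\gamma_md^{1/m}$, where $\gamma_2=2/\sqrt3$, $\gamma_3=2^{1/3}$ and $\gamma_4=\sqrt2$ \cite[Chapter~II]{MH73}.

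Since $\gamma_4\cdot49^{1/4}=\sqrt{14}<4$, there is $r\in M$ with $r^2=2$.
The orthogonal projection of $M$ to $r^\perp$ has determinant $49/2$.
So it contains a nonzero vector of square at most $49^{1/3}<3.7$.
Lift this vector to $v\in M$ with $(v,r)\in\{0,1\}$.
Then $v^2<3.7+(v,r)^2/2$.
If $v^2=2$, we are done.

Otherwise $v^2=4$ and $(v,r)=1$.
The sublattice $P:=\ZZ r+\ZZ v$ has determinant $7$, and $P^*=P+\ZZ\,s/7$ for $s:=2v-r$.
Since $s^2=14$, we have $(s,M)\subset7\ZZ$ by \eqref{eq:seven-divides}.
Thus the orthogonal projection of $M$ to $P_\QQ$ pairs integrally with $P^*$, so it lies in $P$.
It follows that $M=P\oplus P^\perp$, where $P^\perp$ is even of rank $2$ and determinant $7$.
Since $\gamma_2\sqrt7<4$, it contains a vector of square $2$.
\end{proof}

In the next lemma, the criterion $|(\delta,\delta')|\geq3$ for two mirrors to be disjoint at infinity, and its verification by congruences, are as in \cite[Lemma~3.1 and \S4.2]{Kik26}.
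We apply it only between two classes of roots.

\begin{lemma}\label{lem:two-types}
The boundary $\partial D_0$ of the truncated nef chamber of $X$ is disconnected.
\end{lemma}

\begin{proof}
By \eqref{eq:mod-seven}, a root $\delta$ satisfies $\varepsilon(\delta)\cdot\varepsilon(\delta)=1$.
This equation has eight solutions in $\FF_7^2$, which we divide into two types:
\[
 \text{type I:}\ \ (\pm1,0),\ (0,\pm1);
 \qquad
 \text{type II:}\ \ (\pm2,\pm2).
\]
The type of $\delta$, and of $H_\delta$, is by definition that of $\varepsilon(\delta)$.
The roots $(0,0,1,0)$ and $(1,1,2,2)$ have types I and II, respectively.

The reflection $s_\delta$ induces on $\FF_7^2$ the reflection in $\varepsilon(\delta)$.
For type I, this changes the sign of one coordinate.
For type II, it is $(x,y)\mapsto\pm(y,x)$.
Thus $W$ preserves types.
Every mirror is a $W$-translate of the mirror of a facet, so $D$ has facets of both types.

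If $\delta$ and $\delta'$ have different types, then $(\delta,\delta')\equiv\pm4\pmod7$ by \eqref{eq:mod-seven}.
Hence $|(\delta,\delta')|\geq3$.
Their span is then indefinite, and its orthogonal complement is negative definite.
It follows that $H_\delta\cap H_{\delta'}=\varnothing$ and, by \eqref{eq:vertical}, that no $\overline{B_f}$ meets both mirrors.

Let $Z_1$ be the union of the mirrors of type I and of the closed horoballs $\overline{B_f}$ which meet them.
Let $Z_2$ be the union of all other mirrors and closed horoballs.
These sets are disjoint, they are closed by local finiteness, and they cover $\partial D_0$.
Both of them meet $\partial D_0$, because every facet does.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counterexample}]
Lemma~\ref{lem:two-roots} and \eqref{eq:shioda-tate} give $\mr(X)\leq2$.
For $f=(1,0,0,0)$, the roots of $M_f=\cO^2$ are $(\pm1,0)$ and $(0,\pm1)$.
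Hence $\mr(X)=2$.
By Lemma~\ref{lem:two-types} and Proposition~\ref{prop:criterion} with $n=5$, we have $\vcd\Aut(X)=4$.
\end{proof}

\begin{remark}
We have not enumerated the finite exceptional sets in Theorems~A and~B, and the bounds coming from our proofs are far too large for that purpose.
In particular, we do not know whether Mukai's conjecture has an exception with $\rho(X)\geq7$, or one in which $X$ admits an elliptic fibration with a section.
\end{remark}

\end{document}
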